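\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\HD}{HD}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Lower bounds for weak epsilon-nets\\ from rounded hyperplanes and bent lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{weak $\frac1r$-net} for a finite set $X\subset\R^d$ is a set that meets every convex set containing at least $|X|/r$ points of $X$. For fixed $k\ge2$ and $d\ge\binom{k+2}{2}-2$ we construct sets $X$ whose weak $\frac1r$-nets all have $\Omega(r^k)$ points. This gives $\Omega(r^2)$ in $\R^4$ and the exponent $\sqrt{2d}-O(1)$ in general, asymptotically twice the exponent recently obtained by Bhore, Browne, and Zheng.

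In the plane we raise the $\Omega(r\log r)$ bound of Bukh, Matou\v{s}ek, and Nivasch to $\Omega(r\log^4r/(\log\log r)^3)$. Together with a bound of $\Omega(r^2\log r)$ in $\R^7$, these results improve the known lower bound in every dimension $d\ge2$ except $d=3$.

We also show that $\sqrt d$ is the correct order of the exponent for sets with polynomially bounded integer coordinates. The sets giving the $\Omega(r^k)$ bound lie in $\Z^d\cap[0,r^2]^d$, and every subset of this grid has a weak $\frac1r$-net of size $O(r^{2\sqrt d+1})$.
\end{abstract}

\section{Introduction and statement of results}

\paragraph{\boldmath Weak $\eps$-nets.}
Given a finite set $X\subset\R^d$ and a number $r=1/\eps\ge1$, a \emph{weak $\frac1r$-net} for $X$ is a set $N\subset\R^d$ with a point in every convex set that contains at least $|X|/r$ points of $X$. The notion goes back to Haussler and Welzl \cite{HW}, and it is a key ingredient of the $(p,q)$-theorem of Alon and Kleitman \cite{AK}. We write $f(X,r)$ for the least size of such a net, and $f(d,r)$ for the supremum of $f(X,r)$ over all finite $X\subset\R^d$. The dimension is always fixed, and implicit constants may depend on it.

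Alon, B\'ar\'any, F\"uredi, and Kleitman \cite{ABFK} showed that $f(d,r)$ is finite and that $f(2,r)=O(r^2)$. Chazelle et al.\ \cite{CEGGSW} proved an upper bound of $r^d$ times a polylogarithmic factor (see also \cite{MW}). The best upper bounds are due to Rubin \cite{Rubin2,Rubind}. Up to an arbitrarily small additive constant, his exponents are $3/2$ for $d=2$, $2.558$ for $d=3$, and slightly less than $d-\frac12$ for $d\ge4$.

The first superlinear lower bound in fixed dimension, $f(d,r)=\Omega(r\log^{d-1}r)$, was obtained by Bukh, Matou\v{s}ek, and Nivasch \cite{BMN} from their stretched grid. To our knowledge it has remained the best bound in the plane. For $d\ge3$, Bhore, Browne, and Zheng \cite{BBZ} recently proved
\[
f(d,r)=\Omega(r^{\gamma_d}),\qquad
\gamma_d=\frac12\left\lfloor\frac{\sqrt{8d+25}-1}{2}\right\rfloor=\sqrt{d/2}+O(1).
\]
We improve on both results.

\begin{theorem}\label{t:high}\
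\begin{enumerate}
\item[\rm(i)] Let $k\ge2$ and $d\ge\binom{k+2}{2}-2$ be fixed integers. For every $r\ge1$ there is a set $X\subseteq\Z^d\cap[0,r^2]^d$ with $f(X,r)=\Omega(r^k)$.
\item[\rm(ii)] $f(7,r)=\Omega(r^2\log r)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:plane}
In the plane,
\[
f(2,r)=\Omega\left(\frac{r\log^4r}{(\log\log r)^3}\right).
\]
\end{theorem}

The largest $k$ allowed in Theorem~\ref{t:high}(i) is $\lfloor(\sqrt{8d+17}-3)/2\rfloor$. It exceeds $\sqrt{2d}-\frac52$, and it is at least $2\gamma_d-2$, so it is larger than $\gamma_d$ for all $d\ge12$. The table compares the bounds in small dimensions.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|ccccccc}
$d$ & $2$ & $3$ & $4$--$6$ & $7$ & $8$--$11$ & $12$ & $13$--$17$\\ \hline
\cite{BMN,BBZ} & $r\log r$ & $r^{3/2}$ & $r^{3/2}$ & $r^2$ & $r^2$ & $r^{5/2}$ & $r^{5/2}$\\
this paper & $r\log^{4-o(1)}r$ & --- & $r^2$ & $r^2\log r$ & $r^3$ & $r^3$ & $r^4$
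\end{tabular}
\end{center}

\paragraph{Depth and a deletion lemma.}
For a finite $S\subset\R^d$ and a point $z\in\R^d$, let $\depth(z,S)$ be the least number of points whose deletion from $S$ leaves $z$ outside the convex hull of the rest. By separation, this equals the minimum of $|S\cap H|$ over all closed halfspaces $H$ containing $z$; that is, it is the Tukey depth. All our lower bounds use the following probabilistic form of the counting argument in \cite{BBZ}.

\begin{lemma}[Deletion]\label{l:delete}
Let $X\subset\R^d$ be finite, let $\ell\ge2|X|/r$, and let $S$ be an $\ell$-point subset of $X$ drawn from some probability distribution. If $\E[\depth(z,S)]\le\lambda$ for every $z\in\R^d$, then $f(X,r)\ge\ell/(2\lambda)$.
\end{lemma}

\begin{proof}
Let $|N|<\ell/(2\lambda)$. For some outcome $S$ we have $\sum_{z\in N}\depth(z,S)<\ell/2$. After deleting fewer than $\ell/2$ points from this $S$, we are left with at least $|X|/r$ points whose convex hull avoids $N$.
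\end{proof}

\paragraph{Rounded hyperplanes.}
Bhore et al.\ start from a grid in which many hyperplanes contain many points, and they lift it by quadratic monomials. A convex combination of lifted points of a hyperplane then reveals linear equations for that hyperplane. We keep this framework; for $k=2$ our lift is exactly their map $(x,y)\mapsto(x,y,x^2,xy)$. Quadratic lifts had appeared earlier in lower bounds for range searching, for hyperplanes in Erickson \cite{Erickson} and for slabs in Afshani \cite{Afshani}.

The gain comes from giving up exact incidences. If $x$ ranges over an integer grid of side $q$ and $a$ has integer entries up to $q$, then $y=a\cdot x+b$ needs about $q^2$ values, and a hyperplane holds about a $q^{-2}$ fraction of the points. We take \emph{real} coefficients $a\in[0,1]^{k-1}$ and use the graph of $\lfloor a\cdot x+b\rfloor$, which holds about a $q^{-1}$ fraction. A net point now determines $a$ only approximately. However, it determines an ellipsoid, and its depth is bounded in terms of the volume of this ellipsoid, while its chance of lying in the convex hull is bounded in terms of the reciprocal volume. The two factors cancel. Theorem~\ref{t:high} is proved in Section~\ref{s:high}.

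\paragraph{Bent lines.}
For the planar bound we take arithmetic progressions in a high-dimensional box and map them to the plane by a generic linear map plus a tiny quadratic term. Each progression becomes a very flat parabolic arc. Generic projections of high-dimensional grids were used for $\eps$-nets with respect to lines by Alon \cite{Alon} and by Balogh and Solymosi \cite{BS}. For us their role is to ensure that three arcs have overlapping convex hulls only near the image of a common point of the original lines.

A point at height $h$ above such a crossing is deep only in arcs whose thickness is comparable to $h$. So if the arcs come in $L$ different orders of thickness, each order needs its own net points, and we gain a factor of $L$. This is analogous to the way in which the $\log r$ shapes of boxes contribute in \cite{BMN}. The thickness of our arcs is a product of four independently adjustable factors, each with about $\log r$ possible orders of magnitude. Theorem~\ref{t:plane} is proved in Section~\ref{s:plane}.

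The theorem has a consequence for the Hadwiger--Debrunner numbers. Keller \cite{Keller} names $q\ge C\log p$ as a natural candidate for the range in which $\HD_2(p,q)=p-q+1$. Since $\HD_d(p,q)\ge f(d,p/q)$ (see \cite{BBZ,Keller}), Theorem~\ref{t:plane} rules this out: for a constant $c>0$ and large $p$, we have $\HD_2(p,q)>p$ whenever $3\le q\le c\log^4p/(\log\log p)^3$.

\paragraph{Sets with small coordinates.}
The exponent in Theorem~\ref{t:high} is of order $\sqrt d$, while the exponent in the general upper bound is of order $d$. For subsets of a grid of polynomial size we show that $\sqrt d$ is the truth.

\begin{theorem}\label{t:upper}
Let $d,m\ge1$ be fixed integers. For every integer $q\ge2$, every $r\ge1$, and every nonempty $X\subseteq\{0,1,\ldots,q\}^d$,
\[
f(X,r)=O\bigl(r^{(m+1)/2}\,q^{d/m}\log^2(qr)\bigr).
\]
\end{theorem}

\begin{corollary}\label{c:grid}
For fixed $A>0$, every nonempty $X\subseteq\Z^d\cap[0,r^A]^d$ satisfies $f(X,r)=O(r^{\sqrt{2Ad}+1})$. In particular, for $d\ge4$ the maximum of $f(X,r)$ over $X\subseteq\Z^d\cap[0,r^2]^d$ is
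\[
\Omega\bigl(r^{\sqrt{2d}-5/2}\bigr)\qquad\text{and}\qquad O\bigl(r^{2\sqrt d+1}\bigr).
\]
\end{corollary}

These are proved in Section~\ref{s:upper}. The net consists of barycenters of short tuples, as in the dimension-free approximate nets of Adiprasito, B\'ar\'any, Mustafa, and Terpai \cite{ABMT}. Here a counting argument shows that such barycenters are often deep, and so they pierce the convex sets exactly. We have not been able to remove the restriction on the coordinates.

\section{Rounded hyperplanes}\label{s:high}

We write $[q]=\{1,\ldots,q\}$. Let $s:=k-1$ and $q:=\lfloor r/(4k)\rfloor$. We may assume $q\ge2$, since a single point serves for bounded $r$. Put
\[
Y:=[q]^s\times\{0,1,\ldots,kq\}.
\]
We write the points of $Y$ as $(x,y)$ with $x=(x_1,\ldots,x_s)$, and we lift them by the injective map
\[
\Lambda(x,y):=\bigl((x_i)_{i\le s},\ y,\ (x_ix_j)_{i\le j\le s},\ (x_iy)_{i\le s}\bigr).
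\]
It has $2s+1+\binom{s+1}{2}=\binom{k+2}{2}-2$ coordinates, all of them integers between $0$ and $kq^2\le r^2$. For $a\in[0,1]^s$ and $b\in[0,q]$ define the \emph{rounded hyperplane}
\[
S_{a,b}:=\bigl\{(x,\lfloor a\cdot x+b\rfloor):x\in[q]^s\bigr\}\subseteq Y.
\]
It has one point over each $x$, and so
\begin{equation}\label{e:size}
|S_{a,b}|=q^s=\frac{|Y|}{kq+1}\ge\frac{2|Y|}{r}.
\end{equation}

A \emph{representation} of a point $z$ on a set $T\subseteq Y$ is a probability distribution on $T$ under which $\Lambda$ has mean $z$. One exists if and only if $z\in\conv\Lambda(T)$. We write $\av g$ for the mean of a function $g$ under a representation. If $g$ is a constant plus a linear combination of the coordinates of $\Lambda$, then $\av g$ depends only on $z$.

\subsection{The general bound}

\begin{lemma}\label{l:round}
Let $a\in[0,1]^s$ and $b\in[0,q]$ be uniformly random and independent. Then for every point $z$,
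\[
\E\bigl[\depth(z,\Lambda(S_{a,b}))\bigr]\le\frac{(9s)^s}{q}.
\]
\end{lemma}

\begin{proof}
We may assume $z\in\conv\Lambda(Y)$, since otherwise the depth is always $0$. The means $\bar x:=\av x$ and $\bar y:=\av y$ and the covariance matrix $\av{(x-\bar x)(x-\bar x)^T}$ depend only on $z$. Fix an orthonormal basis $u_1,\ldots,u_s$ of eigenvectors of this matrix, with eigenvalues $\sigma_1^2,\ldots,\sigma_s^2$, where $\sigma_i\ge0$. Put $\tilde x_i:=u_i\cdot(x-\bar x)$. In every representation of $z$,
\[
\av{\tilde x_i}=0,\qquad \av{\tilde x_i^2}=\sigma_i^2,\qquad \av{\tilde x_i\tilde x_j}=0\quad(i\ne j).
\]
The numbers $c_i:=\av{\tilde x_iy}$ also depend only on $z$.

First we bound the depth. Every representation of $z$ satisfies
\[
\Bigl\langle\sum_{i=1}^s\frac{\tilde x_i^2}{(1+\sigma_i)^2}\Bigr\rangle\le s.
\]
So its support contains a point $(x,y)$ with $x$ in the box
\[
R:=\bigl\{x\in\R^s:|\tilde x_i|\le\sqrt s\,(1+\sigma_i)\text{ for all }i\bigr\}.
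\]
Hence, if we delete from $S_{a,b}$ the points over $R$, then $z$ has no representation on the rest. The unit cubes centered at the integer points of $R$ have disjoint interiors, and they lie in the box obtained from $R$ by lengthening each side by $\sqrt s$. Therefore, for all $a$ and $b$,
\begin{equation}\label{e:depth}
\depth(z,\Lambda(S_{a,b}))\le|R\cap\Z^s|\le\prod_{i=1}^s3\sqrt s\,(1+\sigma_i).
\end{equation}

Next we bound the probability that the depth is nonzero, that is, that $z$ has a representation on $S_{a,b}$. On $S_{a,b}$ we have
\[
y=a\cdot\bar x+b+\sum_{i=1}^s(u_i\cdot a)\,\tilde x_i-e,
\]
where the rounding error $e=e(x)$ lies in $[0,1)$. We take the mean of this identity, and also the mean of its product with $\tilde x_i$. By the Cauchy--Schwarz inequality $|\av{\tilde x_ie}|\le\sigma_i$, and so
\[
0\le a\cdot\bar x+b-\bar y\le1,\qquad |c_i-\sigma_i^2\,(u_i\cdot a)|\le\sigma_i.
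\]
For each fixed $a$, the first condition has probability at most $1/q$. As $a$ ranges over $[0,1]^s$, the number $u_i\cdot a$ ranges over an interval of length at most $\sqrt s$. So the second condition confines $u_i\cdot a$ to an interval, depending only on $z$, of length at most
\[
\min\Bigl(\sqrt s,\frac2{\sigma_i}\Bigr)\le\frac{\sqrt s+2}{1+\sigma_i}\le\frac{3\sqrt s}{1+\sigma_i},
\]
where $2/0=\infty$. Since the $u_i$ are orthonormal, it follows that
\begin{equation}\label{e:prob}
\Pr\bigl[z\in\conv\Lambda(S_{a,b})\bigr]\le\frac1q\prod_{i=1}^s\frac{3\sqrt s}{1+\sigma_i}.
\end{equation}
Multiplying \eqref{e:depth} and \eqref{e:prob} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:high}(i)]
Let $X:=\Lambda(Y)$, padded with zero coordinates if $d>\binom{k+2}2-2$. By \eqref{e:size} and Lemmas~\ref{l:delete} and~\ref{l:round},
\[
f(X,r)\ge\frac{q^{s+1}}{2(9s)^s}=\Omega(r^k).\qedhere
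\]
\end{proof}

This analysis is tight, because $X$ is a net for itself and has $O(r^k)$ points.

\subsection{Dimension seven}

For $k=3$ the map $\Lambda$ has eight coordinates. If we drop one, we lose a factor of $r$, but we can win back a logarithm by letting $a_2$ range over many scales.

\begin{proof}[Proof of Theorem~\ref{t:high}(ii)]
We use $Y$ and $S_{a,b}$ with $k=3$ and $s=2$, and the injective lift
\[
\Lambda'(x_1,x_2,y):=(x_1,\ x_2,\ y,\ x_1^2,\ x_1x_2,\ x_1y,\ x_2y).
\]
Representations now refer to $\Lambda'$. Let $J:=\lfloor\log_2q\rfloor$. Choose $a_1\in[0,1]$, $b\in[0,q]$, and $j\in\{0,\ldots,J-1\}$ uniformly and independently, and put $a_2:=2^{-j}$. By \eqref{e:size} and Lemma~\ref{l:delete}, it suffices to show that every $z\in\conv\Lambda'(Y)$ has expected depth $O(1/J)$ in $\Lambda'(S_{a,b})$.

Define $\bar x$ and $\bar y$ as before, and let
\[
\tilde x_1:=x_1-\bar x_1,\qquad \sigma:=\av{\tilde x_1^2}^{1/2},\qquad \tilde x_2:=x_2-\bar x_2-\rho\,\tilde x_1,
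\]
where $\rho:=\av{\tilde x_1x_2}/\sigma^2$ if $\sigma>0$ and $\rho:=0$ otherwise. Then $\av{\tilde x_1\tilde x_2}=0$. The numbers $\sigma$, $\rho$, and $c_i:=\av{\tilde x_iy}$ depend only on $z$. The number $\tau:=\av{\tilde x_2^2}^{1/2}$ may depend on the representation, but always $\tau^2\le\av{(x_2-\bar x_2)^2}\le q^2$.

On $S_{a,b}$ we have $y=a\cdot\bar x+b+(a_1+\rho a_2)\tilde x_1+a_2\tilde x_2-e$ with $0\le e<1$. As in Lemma~\ref{l:round}, every representation of $z$ on $S_{a,b}$ satisfies
\[
0\le a\cdot\bar x+b-\bar y\le1,\qquad |c_1-(a_1+\rho a_2)\sigma^2|\le\sigma,\qquad |c_2-2^{-j}\tau^2|\le\tau.
\]
For fixed $j$, the first two conditions hold with probability at most $3/(q(1+\sigma))$. Since $2^j\le q$, the third condition implies
\[
2^j|c_2|\le\tau^2+2^j\tau\le2q^2\qquad\text{and}\qquad\tau\le\tau_j:=2^j+\sqrt{2^j|c_2|}.
\]
Thus every representation of $z$ on $S_{a,b}$ has $\av{\tilde x_1^2/(1+\sigma)^2+\tilde x_2^2/\tau_j^2}\le2$. Its support therefore contains a point with $|\tilde x_1|\le\sqrt2\,(1+\sigma)$ and $|\tilde x_2|\le\sqrt2\,\tau_j$. At most $4(1+\sigma)\cdot4\tau_j$ integer pairs $(x_1,x_2)$ satisfy these inequalities, and this bounds the depth of $z$. Hence
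\[
\E\bigl[\depth(z,\Lambda'(S_{a,b}))\bigr]\le\frac{48}{qJ}\sum_{\substack{0\le j<J\\ 2^j|c_2|\le2q^2}}\Bigl(2^j+\sqrt{2^j|c_2|}\Bigr).
\]
The sum consists of two geometric series, each with largest term $O(q)$. So the right-hand side is $O(1/J)$.
\end{proof}

\section{The lower bound in the plane}\label{s:plane}

In this section $r$ is large, logarithms are binary, and
\[
B:=\Bigl\lfloor\frac{\log r}2\Bigr\rfloor,\qquad D:=\Bigl\lfloor\frac{\log r}{100\log\log r}\Bigr\rfloor,\qquad L:=BD^3.
\]
Our goal is the bound $f(2,r)=\Omega(rL)$.

\subsection{Progressions in a box}

We call the integers $t\in\{0,\ldots,L-1\}$ \emph{types}. Each type is written uniquely as
\begin{equation}\label{e:digits}
t=b+Bc+BDj+BD^2i,\qquad 0\le b<B,\quad 0\le c,j,i<D,
\end{equation}
and $b,c,j,i$ will denote these digits of $t$.

We work in $\R^M$ with $M:=5D+1$, and we write its points as
\[
p=(u_0,\ldots,u_{D-1};\ y_0,\ldots,y_{D-1};\ \eta_0,\ldots,\eta_{D-1};\ \xi).
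\]
Here each $u_\nu$ and each $\eta_\nu$ lies in $\R^2$, and $y_\nu,\xi\in\R$. Let $P$ be the set of integer points with
\[
u_\nu,\eta_\nu\in[2L^2]^2\ \text{ and }\ y_\nu\in[L]\ \text{ for all }\nu,\qquad \xi\in[2W],
\]
where $W:=\lfloor rL/(4n_0)\rfloor$ and $n_0:=(2L^2)^{4D}L^D$. Since $L\le\log^4r$, we have $n_0\le r^{0.36+o(1)}$, and hence $W\ge2^BL$. The size $n:=|P|=2Wn_0$ satisfies
\begin{equation}\label{e:n}
rL/4\le n\le rL/2.
\end{equation}

For a type $t$, let $v_t\in\Z^M$ be the vector with
\[
u_i=(1,t),\qquad y_j=1,\qquad \eta_c=(1,t),\qquad \xi=2^b,
\]
and with all other entries $0$. No two of these vectors are parallel. A \emph{progression of type $t$} is a set
\[
\{p+\tau v_t:\tau=0,1,\ldots,L-1\},
\]
where $p\in P$ has $y_j=1$, $u_i,\eta_c\in[L^2]^2$, and $\xi\in[W]$. Every progression is an $L$-point subset of $P$. Distinct progressions of the same type lie on distinct parallel lines, because $p$ is the only point of its line with $y_j=1$. There are $n/(32L)$ progressions of each type, so the family $\cS$ of all progressions has
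\begin{equation}\label{e:S}
|\cS|=n/32.
\end{equation}

\subsection{Projecting and bending}

We need the following standard property of generic projections.

\begin{lemma}\label{l:generic}
Let $P\subset\R^M$ be finite, and let $\mathcal G$ be a finite set of lines in $\R^M$. There is a dense set of linear maps $\Psi\colon\R^M\to\R^2$ that are injective on $P$ and on each line of $\mathcal G$, and that satisfy:
\begin{enumerate}
\item[\rm(a)] Distinct parallel lines of $\mathcal G$ have disjoint images.
\item[\rm(b)] If the images of three pairwise nonparallel lines of $\mathcal G$ have a common point, then so do the lines themselves.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that each of the finitely many requirements holds outside the zero set of a nonzero polynomial in the entries of $\Psi$. This is clear for injectivity. It is also clear for (a), since $\det(\Psi v,\Psi v')$ is a nonzero polynomial whenever $v$ and $v'$ are linearly independent.

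For (b), let $g_\nu=p_\nu+\R a_\nu$, $\nu=1,2,3$, be pairwise nonparallel lines with no common point. Every $z\in\Psi(g_\nu)$ satisfies the affine equation $\det(\Psi a_\nu,z-\Psi p_\nu)=0$. Let $\Delta(\Psi)$ be the $3\times3$ determinant formed by the coefficients of these equations. It vanishes if the images have a common point. To see that it is not identically zero, we find a $\Psi$ for which the images are lines, two of them cross, and the third avoids the crossing.

Suppose that two of the lines, say $g_1$ and $g_2$, meet in a point $o$. Then any $\Psi$ that keeps both pairs $\{a_1,a_2\}$ and $\{a_3,p_3-o\}$ linearly independent will do. Otherwise the lines are pairwise skew. Choose $o\in g_1$, and choose $o'\in g_2$ outside the plane spanned by $o$ and $g_3$. The same two pairs are linearly independent modulo $o'-o$. So we can take a $\Psi$ that vanishes on $o'-o$ and keeps both pairs independent.
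\end{proof}

For $\theta\in\R$ let $\varphi_\theta(z_1,z_2):=z_2-\theta z_1$.

\begin{lemma}\label{l:map}
There are a map $\Phi\colon\R^M\to\R^2$, injective on $P$, and a number $w>0$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For every type $t$ and every $p\in\conv P$ there are numbers $\theta_t$ and $w_t$, with $|\theta_t-t|<\frac14$ and $2^{t-1}w<w_t<2^{t+1}w$, such that
\[
\varphi_{\theta_t}\bigl(\Phi(p+\tau v_t)-\Phi(p)\bigr)=w_t\tau^2\qquad\text{for all }\tau\in\R.
\]
\item[\rm(ii)] Let $\cS'\subseteq\cS$ with $|\cS'|\ge3$, and suppose that the sets $\conv\Phi(S)$, $S\in\cS'$, have a common point. Then the members of $\cS'$ have distinct types, and the segments $\conv S$, $S\in\cS'$, have a common point in $\R^M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a linear map $\Psi_0$ and a homogeneous quadratic map $Q$ from $\R^M$ to $\R^2$ by
\[
\Psi_0(p):=\sum_{\nu=0}^{D-1}2^{-BD^2\nu}u_\nu-\Bigl(0,\ \sum_{\nu=0}^{D-1}2^{BD\nu-L-2}y_\nu\Bigr),\qquad
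Q(p):=\xi\sum_{\nu=0}^{D-1}2^{B\nu}\eta_\nu.
\]
For a type $t$ put $\beta_t:=2^{BDj+BD^2i-L-2}$. Then $\beta_t\le\frac18$, and
\[
\Psi_0(v_t)=2^{-BD^2i}\,(1,t-\beta_t),\qquad Q(v_t)=2^{b+Bc}\,(1,t).
\]
So the vectors $\Psi_0(v_t)$ and $Q(v_t)$ are nearly parallel, with slopes differing by $\beta_t$.

Let $U_t\subset\R^2$ be the open set of nonvertical vectors whose slope $\theta$ satisfies $\frac12\beta_t<t-\theta<2\beta_t$. It contains $\Psi_0(v_t)$. Apply Lemma~\ref{l:generic} to $P$ and the lines spanned by the progressions, and choose $\Psi$ so close to $\Psi_0$ that $\Psi(v_t)\in U_t$ for all $t$. We set
\[
\Phi:=\Psi+\delta Q,\qquad w:=2^{-L-2}\delta,
\]
where $\delta>0$ is sufficiently small. Then $\Phi$ is injective on $P$.

For (i), expand
\[
\Phi(p+\tau v_t)-\Phi(p)=\tau A+\tau^2\delta\,Q(v_t).
\]
As $\delta\to0$, the vector $A$ tends to $\Psi(v_t)$, uniformly for $p\in\conv P$. So we may assume $A\in U_t$. Let $\theta_t$ be the slope of $A$. Then $|\theta_t-t|<2\beta_t\le\frac14$ and $\varphi_{\theta_t}(A)=0$, and the identity in (i) holds with
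\[
w_t:=\delta\,\varphi_{\theta_t}(Q(v_t))=\delta\,2^{b+Bc}(t-\theta_t).
\]
By \eqref{e:digits} we have $\delta\,2^{b+Bc}\beta_t=2^tw$, which gives the bounds on $w_t$.

For (ii), note that $\conv\Phi(S)$ lies within distance $O(\delta)$ of the compact segment $\Psi(\conv S)$. There are finitely many subfamilies $\cS'$. So for small $\delta$, the sets $\conv\Phi(S)$, $S\in\cS'$, can have a common point only if the segments $\Psi(\conv S)$ have a common point $z_0$. In that case the types are distinct, by Lemma~\ref{l:generic}(a). By Lemma~\ref{l:generic}(b), every three of the lines spanned by the members of $\cS'$ are concurrent, so all of them pass through one point $p$. Their images have distinct slopes, and hence $\Psi(p)=z_0$. Since $\Psi$ is injective on each line, $p$ lies in each segment $\conv S$.
\end{proof}

\subsection{The total depth of a point}

\begin{lemma}\label{l:total}
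There is an absolute constant $C$ such that for every $z\in\R^2$,
\[
\sum_{S\in\cS}\depth(z,\Phi(S))\le CL.
\]
\end{lemma}

\begin{proof}
Only the family $\cS':=\{S\in\cS:z\in\conv\Phi(S)\}$ contributes. If $|\cS'|\le2$, the sum is at most $2L$. Otherwise, by Lemma~\ref{l:map}(ii), we can write $\cS'=\{S_t:t\in I\}$, where $S_t$ has type $t$, and the segments $\conv S_t$ share a point $p$. Take $\theta_t$ and $w_t$ for this $p$ from Lemma~\ref{l:map}(i), and put
\[
\zeta=(\zeta_1,\zeta_2):=z-\Phi(p),\qquad \kappa_t:=\varphi_{\theta_t}(\zeta)/w_t\quad(t\in I).
\]
The points of $S_t$ have the form $p+\tau v_t$, where the values of $\tau$ are spaced one unit apart and satisfy $|\tau|\le L$. Since $z\in\conv\Phi(S_t)$, Lemma~\ref{l:map}(i) gives $0\le\kappa_t\le L^2$. The closed halfplane $\{z':\varphi_{\theta_t}(z')\le\varphi_{\theta_t}(z)\}$ contains $z$, and it contains $\Phi(p+\tau v_t)$ exactly when $\tau^2\le\kappa_t$. Hence
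\[
\depth(z,\Phi(S_t))\le1+2\sqrt{\kappa_t}.
\]
As $|I|\le L$, it remains to prove that $\sum_{t\in I}\sqrt{\kappa_t}=O(L)$.

Call $t\in I$ \emph{exceptional} if $|\varphi_{\theta_t}(\zeta)|<|\zeta_1|/4$. Any two of the slopes $\theta_t$ differ by more than $\frac12$, so at most one $t$ is exceptional. Let $t$ be the smallest member of $I$ that is not exceptional. For $h\ge0$ with $t+h\in I$,
\[
|\varphi_{\theta_{t+h}}(\zeta)|\le|\varphi_{\theta_t}(\zeta)|+\bigl(h+\tfrac12\bigr)|\zeta_1|\le(4h+3)\,|\varphi_{\theta_t}(\zeta)|.
\]
Also $w_{t+h}\ge2^{h-2}w_t$, and so $\kappa_{t+h}\le(4h+3)2^{2-h}\kappa_t\le(4h+3)2^{2-h}L^2$. At most one member of $I$ is smaller than $t$. Therefore
\[
\sum_{t'\in I}\sqrt{\kappa_{t'}}\le L+L\sum_{h\ge0}\sqrt{(4h+3)2^{2-h}}=O(L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Let $X:=\Phi(P)$, and choose $S\in\cS$ uniformly at random. By \eqref{e:n}, the set $\Phi(S)$ has $L\ge2|X|/r$ points. By \eqref{e:S} and Lemma~\ref{l:total}, every $z\in\R^2$ has expected depth at most $32CL/n$ in $\Phi(S)$. Lemma~\ref{l:delete} and \eqref{e:n} give
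\[
f(X,r)\ge\frac n{64C}\ge\frac{rL}{256C}=\Omega\left(\frac{r\log^4r}{(\log\log r)^3}\right).\qedhere
\]
\end{proof}

\section{The upper bound for sets with small coordinates}\label{s:upper}

The main step says that in any subset of the grid, the barycenter of a few random points has a good chance of being deep. The reason is that there are few possible sums, and a tuple all of whose partial barycenters are shallow can be recovered cheaply from its sum.

\begin{lemma}\label{l:peel}
Let $t_1,\ldots,t_m>0$ satisfy $m!\,(mq+1)^d\,t_1t_2\cdots t_m\le\frac12$, and let $S\subseteq\{0,\ldots,q\}^d$ be nonempty. Then there is a $j\in[m]$ such that, with probability at least $2^{-m-1}$, the barycenter of $j$ independent uniformly random points of $S$ has depth at least $t_j|S|$ in $S$.
\end{lemma}

\begin{proof}
For each $z\in\R^d$ fix a closed halfspace $H(z)\ni z$ that contains exactly $\depth(z,S)$ points of $S$. For a tuple $(x_1,\ldots,x_m)\in S^m$ and a nonempty $J\subseteq[m]$, let $\bar x_J$ be the barycenter of the points $x_i$ with $i\in J$. Call the tuple \emph{shallow} if $\depth(\bar x_J,S)<t_{|J|}|S|$ for every nonempty $J$.

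A halfspace containing $\bar x_J$ contains some $x_i$ with $i\in J$. We apply this to $J=[m]$, move the point found to the last position, and repeat with the remaining points. In this way every shallow tuple can be permuted into a shallow tuple with
\begin{equation}\label{e:order}
x_j\in H(\bar x_{[j]})\qquad\text{for }j=1,\ldots,m.
\end{equation}

Let us count the shallow tuples satisfying \eqref{e:order}. The sum $x_1+\cdots+x_m$ has at most $(mq+1)^d$ possible values. Once $x_1+\cdots+x_j$ is known, so is $H(\bar x_{[j]})$. This leaves fewer than $t_j|S|$ choices for $x_j$, and each choice determines $x_1+\cdots+x_{j-1}$. Allowing for the permutation, the number of all shallow tuples is at most
\[
m!\,(mq+1)^d\prod_{j=1}^mt_j|S|\le\tfrac12|S|^m.
\]
So for some $J$, the inequality $\depth(\bar x_J,S)\ge t_{|J|}|S|$ holds for at least a $2^{-m-1}$ fraction of all tuples. We take $j:=|J|$.
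\end{proof}

We also use the $\eps$-net theorem of Haussler and Welzl \cite{HW} for halfspaces: \emph{for every finite $S\subset\R^d$ and every $t\in(0,1]$, there is a subset $T\subseteq S$ with $|T|\le C_d\,t^{-1}\log(2/t)$ that meets every closed halfspace containing at least $t|S|$ points of $S$.} By separation, $\conv T$ then contains every point whose depth in $S$ is at least $t|S|$.

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Put
\[
V:=r^{(m+1)/2}\bigl(2\,m!\,(mq+1)^d\bigr)^{1/m},\qquad t_j:=r^j/V\quad(j\in[m]).
\]
These numbers satisfy the hypothesis of Lemma~\ref{l:peel} with equality. For each $j$ with $t_j\le1$, let
\[
h_j:=C_d\,t_j^{-1}\log(2/t_j),\qquad p_j:=2^{-m-1}r^{-j},
\]
and let $\mu_j$ be the distribution of the barycenter of $j$ independent uniformly random points of $X$. Let $\mathcal T_j$ be the family of all $T\subseteq X$ with $|T|\le h_j$ and $\mu_j(\conv T)\ge p_j$.

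We have $|\mathcal T_j|\le(|X|+1)^{h_j}$. By the union bound, more than $p_j^{-1}h_j\ln(|X|+1)$ independent samples from $\mu_j$ meet $\conv T$ for all $T\in\mathcal T_j$ with positive probability. So there is a set $N_j$ that meets all these convex hulls and has
\[
|N_j|=O\bigl(r^jt_j^{-1}\log(2/t_j)\log q\bigr)=O(V\log V\log q).
\]
The union $N$ of the sets $N_j$ has the size claimed in the theorem.

Now let $K$ be a convex set such that $S:=X\cap K$ has at least $|X|/r$ points. Take $j$ from Lemma~\ref{l:peel}; necessarily $t_j\le1$. Take $T\subseteq S$ from the $\eps$-net theorem with $t=t_j$. With probability at least $r^{-j}$, all of $j$ random points of $X$ lie in $S$. Given this, their barycenter lies in $\conv T$ with probability at least $2^{-m-1}$. Hence $T\in\mathcal T_j$, and $N$ meets $\conv T\subseteq K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:grid}]
Apply Theorem~\ref{t:upper} with $q:=\lceil r^A\rceil+1$ and $m:=\lceil\sqrt{2Ad}\,\rceil$. The exponent $(m+1)/2+Ad/m$ is strictly less than $\sqrt{2Ad}+1$, which absorbs the logarithms. The lower bound for $A=2$ is Theorem~\ref{t:high}(i).
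\end{proof}

\section{Conclusion}

For sets with integer coordinates at most $r^2$, the optimal exponent of weak $\frac1r$-nets is now known up to a factor of $\sqrt2+o(1)$ as $d\to\infty$. For arbitrary sets it still lies between $\sqrt{2d}-O(1)$ and roughly $d-\frac12$. We conjecture that it is $\Theta(\sqrt d)$ for arbitrary sets as well. By Corollary~\ref{c:grid}, a construction in $\Z^d$ with an exponent linear in $d$ would need coordinates as large as $r^{\Omega(d)}$. Our upper bound, however, gives nothing useful for sets whose coordinates are exponentially large, such as the stretched grid.

The two smallest dimensions remain open. In $\R^3$ we have not improved the bound $\Omega(r^{3/2})$ of \cite{BBZ}. In the plane the gap is between $r\log^{4-o(1)}r$ and $r^{3/2+o(1)}$, and we do not know whether $f(2,r)/r$ grows faster than every power of $\log r$.

\end{document}
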